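\documentclass[11pt,reqno]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\bA}{\mathbb{A}}\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\ob}{ob}
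\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Prob}{Prob}\DeclareMathOperator{\vol}{vol}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\begin{document}
\title{The Hasse principle for random genus one fibrations of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The parity conjecture predicts that a $2$-Selmer group of dimension one
is accounted for by a rational point, and for elliptic curves over
$\bQ$ this follows from the recent $2$-converse theorem. We use it to
prove the Hasse principle for $100\%$ of the complete intersections of
two divisors of bidegree $(r,2)$ in $\bP^m\times\bP^3$, for every
$m\ge22$ and every $r\ge1$. These include Calabi--Yau varieties and
varieties of Kodaira dimension $m$. The main step is to show that the
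generator of an elliptic curve of rank one can be prescribed modulo
$4$, up to sign, at any finite set of places, for a positive proportion
of curves. Consequently, intersections of two quadrics in $\bP^3$ with
a rational point have positive lower density in every congruence class
and real region allowed by local solubility.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$. The Birch and
Swinnerton-Dyer conjecture predicts that the Mordell--Weil rank of $E$
and its $p^\infty$-Selmer rank both have the parity given by the root
number. By the Cassels--Tate pairing, the two ranks have the same
parity exactly when $\dim_{\bF_p}\Sha(E/K)[p]$ is even. This evenness
is Conjecture $\Sha\mathrm{T}_p(K)$ of Mazur and Rubin \cite{MR10}.
\v{C}esnavi\v{c}ius \cite{Ces16} deduced it for curves with complex
multiplication from the $p$-parity conjecture for curves with a
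$p$-isogeny.

The Diophantine value of such statements is that they produce rational
points out of Selmer groups. The case that we need is now available
over $\bQ$.

\begin{thm}[The $2$-converse theorem \cite{OAI26}]\label{conv}
If the $2^\infty$-Selmer corank of $E/\bQ$ is $0$ or $1$, then it
equals the rank of $E(\bQ)$, and $\Sha(E/\bQ)$ is finite. In
particular, if $E(\bQ)[2]=0$ and $\dim\Sel_2(E)=1$, then $E(\bQ)$ has
rank $1$ and $\Sha(E/\bQ)[2]=0$.
\end{thm}

We use only the last assertion. It also follows from the finiteness of
$\Sha$, which has since been announced in general (see
\cite{Geh26}). Neither result says which varieties have rational
points: one still has to find on the variety a genus one curve whose
Jacobian has a small Selmer group of the right parity. Our goal is to
do this for almost all members of certain complete linear systems that
lie beyond the Fano range.

Let $V\cong\bA^{20}$ be the space of pairs of quadratic forms in four
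variables, and let $C_u\subset\bP^3$ be the zero locus of $u\in V$. Fix
$m,r\ge1$, and let $W$ be the space of forms $F(t_0,\dots,t_m)$ of
degree $r$ with coefficients in $V$. The variety
\[
X_F=\{(t,x)\in\bP^m\times\bP^3 : x\in C_{F(t)}\}
\]
is an arbitrary intersection of two divisors of bidegree $(r,2)$. We
order $F\in W(\bZ)$ by the largest absolute value of a coefficient.

\begin{thm}[\S\ref{S7}]\label{main}
Let $m\ge22$ and $r\ge1$. For $100\%$ of $F\in W(\bZ)$ the following
holds: if $X_F(\bQ_v)\ne\emptyset$ for every place $v$, then $X_F$ has
infinitely many rational points.
\end{thm}

A general $X_F$ is smooth of dimension $m+1$, with canonical bundle
$\mathcal{O}(2r-m-1,0)$. It is a Calabi--Yau variety if $2r=m+1$, and
it has Kodaira dimension $m$ if $2r>m+1$. The degree $r$ may be
arbitrarily large compared with $m$. A positive proportion of the $X_F$
are everywhere locally soluble, for instance by Corollary \ref{K3}.

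\bigskip
\noindent{\large\it Curves with prescribed local behavior}
\smallskip

At a place of bad reduction, the soluble fibers of $X_F$ may be
confined to a very small set of local isomorphism classes. Theorem
\ref{main} therefore rests on the following result about curves.

\begin{thm}[\S\ref{S6}]\label{models}
Let $S$ be a finite set of primes. Let $U_\infty\subset V(\bR)$ and
$U_p\subset V(\bZ_p)$, $p\in S$, be open sets such that each $U_v$
contains a $u$ with $C_u$ a smooth curve and
$C_u(\bQ_v)\neq\emptyset$. Then, for all large $H$, there are
$\gg H^{20}$ elements $u\in V(\bZ)$ with $u\in HU_\infty$ and
$u\in U_p$ for $p\in S$, such that $C_u$ is a smooth curve with
infinitely many rational points.
\end{thm}

In terms of elliptic curves, this is a statement about the local
position of a generator.

\begin{thm}[\S\ref{S5}]\label{gen}
For each $v$ in a finite set of places, let $E_v$ be an elliptic curve
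over $\bQ_v$ and let $x_v\in E_v(\bQ_v)/4E_v(\bQ_v)$. When ordered by
height, a positive lower proportion of the elliptic curves $E/\bQ$ have
the following properties.
\begin{enumerate}[label={\upshape(\alph*)}]
\item For each $v$, the curve $E$ has an equation over $\bQ_v$ in a
prescribed small neighborhood of an equation of $E_v$.
\item $E(\bQ)$ has rank $1$, and $\Sha(E/\bQ)[2]=0$.
\item A generator of $E(\bQ)/4E(\bQ)$ maps to $\pm x_v$ for each $v$.
\end{enumerate}
\end{thm}

For small $m$ we obtain a positive proportion in place of $100\%$. The
case $m=r=1$ below is that of the quartic K3 surfaces $Q_1Q_4=Q_2Q_3$.

\begin{cor}[\S\ref{S6}]\label{K3}
Let $m,r\ge1$ and let $S$ be a finite set of primes. Let
$\mathcal U_\infty\subset W(\bR)$ and $\mathcal U_p\subset W(\bZ_p)$,
$p\in S$, be bounded open sets, each containing an $F$ for which $X_F$
has a $\bQ_v$-point on a smooth genus one fiber. Among the
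$F\in W(\bZ)$ that lie in $H\mathcal U_\infty$ and in all the
$\mathcal U_p$, those with $X_F(\bQ)$ infinite have positive lower
density as $H\to\infty$.
\end{cor}

\bigskip
\noindent{\large\it The strategy of proof}

\subsection{Twisting by bounded integers}
We start from a class $\alpha\in\Sel_2(E)$ with the required local
components modulo $2$. We then look for a quadratic twist in which
$\alpha$ spans the Selmer group and has a lift with the required
components modulo $4$. To retain positive density, we may twist only by
integers bounded independently of $E$. The Chebotarev density theorem
is then useless.

A lattice point count replaces it as far as $2$-Selmer groups are
concerned. It tells us nothing about the effect of a twisting prime on
the second descent. We show that this effect is additive in the primes,
and we make the unknown contributions cancel by a coloring argument.
The argument needs one twist of \emph{odd} Selmer rank in which a
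certain Cassels--Tate pairing is nonzero. If there were none, the
average number of lifts of $\alpha$ would exceed the value given by the
mass formula of Bhargava and Shankar.

To pass from curves to fibrations, we use the pairwise independence of
the fibers of a random $X_F$ and a zero--one law.

\subsection{Progress to date}
Poonen and Voloch \cite{PV04} asked how often a random variety
satisfies the Hasse principle. Browning, Le Boudec, and Sawin
\cite{BLS23} proved that $100\%$ of Fano hypersurfaces do, except for
cubic surfaces, which were treated by Browning and Zanoli \cite{BZ26}.
Frei and Sofos \cite{FS26} proved the analogue for conic bundle
surfaces. All of these varieties are rationally connected.

Bhargava \cite{Bha14}, using \cite{BSk14}, proved that a positive
proportion of the curves $C_u$ have a rational point. This is the
closest predecessor of Theorem \ref{models}; it has no congruence
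conditions, and its real region contains the origin.

Producing points by shrinking a Selmer group is Swinnerton-Dyer's
method (see \cite{SD01}). Harpaz \cite{Har19} added a second descent to
it, and Colliot-Th\'el\`ene and Skorobogatov \cite{CTS26} combined it
with the recent results on small Selmer corank. Our twisting steps are
those of Mazur and Rubin \cite{MR10}, and the random walk of
\S\ref{S5} is modeled on \cite{KMR14}. Relations between the
Cassels--Tate pairings of different twists, of which Lemma \ref{add} is
a variant, are due to Smith \cite{Smi16}; see also \cite{Mor23}.
Comparing the $2$- and $4$-Selmer averages to find classes that do not
lift is an idea of \cite[Theorem 3]{BS13}.

\subsection{What is not proved}
We prove no new case of the parity conjecture. The bound $m\ge22$
enters only in Lemma \ref{local}, but we do not reach $100\%$ for
surfaces. The method does not apply to plane cubics, because a
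quadratic twist changes $E[3]$. Among the results used in the proofs,
\cite{OAI26}, \cite{BS13}, and \cite{BSS21} are quoted from preprints.

\subsection{The contents of the paper}
In \S\ref{S2} we recall the counting results that we need. The
substitute for the Chebotarev theorem is proved in \S\ref{S3}. In
\S\ref{S4} we study the second descent under twisting for a single
curve, and in \S\ref{S5} we average over curves to prove Theorem
\ref{gen}. Theorem \ref{models} is deduced in \S\ref{S6}, and Theorem
\ref{main} in \S\ref{S7}.

\subsection{Conventions}
We write $E_{a,b}$ for $y^2=x^3+ax+b$, put $\Delta=4a^3+27b^2$, and
write $E^d$ for the twist of $E$ by $d$. A class in $H^1(k,E[n])$ is
\emph{Kummer} if it comes from $E(k)/nE(k)$. We let $i$ denote the
inclusion $E[2]\to E[4]$ and the maps it induces. A class with
coefficients in $E[4]$ \emph{lifts} its image under
$2\colon E[4]\to E[2]$. The local Tate pairing on $H^1(\bQ_v,E[2])$ is
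written $\langle\ ,\ \rangle$ and takes values in $\bF_2$. Estimates in
$H$ are for $H\to\infty$ with all other data fixed.

\section{Known results on genus one models}\label{S2}

\subsection{The models}\label{orbits}
Let $V_2$ be the space of binary quartic forms, with its action of
$G_2=\PGL_2$. Put $V_4=V$ and $\cG=\GL_2\times\GL_4$, and let
\[
G_4=\{(g,h)\in\cG:\det g\det h=1\}/\{(\lambda^{-2},\lambda)\}.
\]
For $n\in\{2,4\}$ there is an invariant map
$\pi=(a,b)\colon V_n\to\bA^2$, of degrees $(2,3)$ or $(8,12)$. A model
defines a smooth genus one curve exactly when $\Delta\neq0$. In that
case $\pi$ is smooth at the model and the Jacobian is $E=E_{a,b}$.

Let $k$ be a field of characteristic $0$. The $G_n(k)$-orbits with
invariants $(a,b)$ correspond to the classes killed by the obstruction
map $\ob_n\colon H^1(k,E[n])\to\Br k$, and the soluble orbits
correspond to the Kummer classes \cite[\S4]{BH16}. For $n=4$ the class
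of a point $P$ gives $E$ embedded by $3(0)+(P)$. Hence Kummer classes
$x$ and $-x$ give $\cG(k)$-equivalent models.

The map $\ob_n$ is quadratic, and its bilinear form is the cup product
\cite{ONe02}. Since $i$ doubles the divisor class on a torsor,
$\ob_4\circ i=2\ob_2=0$. Therefore, for $k=\bQ_v$,
\begin{equation}\label{obs}
\ob_4(x+i(w))=0\quad\text{if $x$ is a Kummer lift of $\alpha$ and }
\langle\alpha,w\rangle=0 .
\end{equation}

A model over $\bQ$ is \emph{generic} if its class in $H^1(\bQ,E[2])$ is
nonzero. On a small $v$-adic neighborhood of $(a,b)$, the Galois
modules $E[4]$ are identified, compatibly with Kummer classes. The
class of a model is locally constant under this identification.

\subsection{Families}\label{fam}
Let $S$ be a finite set of primes containing $2$ and $3$. Choose a
closed rectangle $D_\infty\subset\bR^2$ of positive area and nonempty
compact open sets $D_p\subset\bZ_p^2$ for $p\in S$, all avoiding
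$\Delta=0$. The \emph{family} $\cF(H)$ consists of the $E_{a,b}$ with
$(a,b)\in\bZ^2$ such that
\begin{itemize}
\item $(a/H^8,b/H^{12})\in D_\infty$, and $(a,b)\in D_p$ for $p\in S$;
\item $p^2\nmid\Delta$ for $p\notin S$;
\item $x^3+ax+b$ has Galois group $S_3$.
\end{itemize}
By the squarefree sieve of \cite[\S3]{BS15}, $\#\cF(H)\sim cH^{20}$
with $c>0$. The second moment of $\#\Sel_2$ over all elliptic curves is
at most $15$ \cite[Theorem 1.1]{BSS21}, so
\begin{equation}\label{second}
\sum_{E\in\cF(H)}(\#\Sel_2(E))^2\ll H^{20}.
\end{equation}

The next two propositions are the results of Bhargava and Shankar
\cite{BS15,BS13} in the form in which we use them.

\begin{prop}\label{tight}
Let $D\subset\bR^2$ be compact and avoid $\Delta=0$, and let $\eps>0$.
Consider the generic $G_n(\bZ)$-orbits in $V_n(\bZ)$ with
$(a/H^8,b/H^{12})\in D$, assumed $\bR$-soluble if $n=4$. There is a
compact set $\Omega\subset V_n(\bR)$ such that, for large $H$, all but
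$\eps H^{20}$ of them meet $H^4\Omega$ if $n=2$, and $H\Omega$ if
$n=4$.
\end{prop}

\begin{proof}
The number of generic orbits of bounded height is asymptotic to the
volume of the corresponding part of a fundamental domain
\cite[\S2]{BS15}, \cite[\S3]{BS13}. This volume is finite. In a dilated
bounded part of the fundamental domain, the number of generic points is
also asymptotic to the volume, by Hilbert irreducibility. Subtracting
the two counts gives the claim; compare \cite[\S4]{Bha14}.
\end{proof}

\begin{prop}\label{mass}
Let $n\in\{2,4\}$. For $v\in S\cup\{\infty\}$, let
$Y_v\subset H^1(\bQ_v,E[n])$ be a set of classes with trivial
obstruction that is locally constant on $D_v$. Assume that $Y_\infty$
consists of Kummer classes and that
$y_v=\#Y_v/\#(E(\bQ_v)/nE(\bQ_v))$ is constant on $D_v$. Count the
pairs $(E,\xi)$ with $E\in\cF(H)$ and $\xi\in H^1(\bQ,E[n])$ of order
$n$, such that $\xi_v\in Y_v$ for $v\in S\cup\{\infty\}$ and $\xi_v$ is
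Kummer for all other $v$. Their number is at most
\[
\Big(n\prod_v y_v+o(1)\Big)\#\cF(H),
\]
with equality if $n=2$ and all the $Y_v$ consist of Kummer classes.
\end{prop}

\begin{proof}
This is the mass computation of \cite[\S3]{BS15} and \cite[\S4]{BS13};
versions with modified local conditions appear in \cite{BSk14} and
\cite[Theorem 2.1]{BSS25}. We recall where the local conditions enter.

Each $\xi$ has locally trivial obstruction, so it gives a generic
rational orbit, with trivial stabilizer. At $p\notin S$ this orbit has
an integral representative \cite[Theorem 1.1]{CFS10}. At $p\in S$ it
has a representative with bounded denominator, because $D_p$ is
compact. As $G_n$ has class number one, the orbit meets a fixed lattice
$N^{-1}V_n(\bZ)$.

One counts the $G_n(\bZ)$-orbits in this lattice, giving each one the
reciprocal of the number of integral orbits in its rational class as
weight, and giving weight $0$ to those that violate a local condition.
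This weight is a product of local weights in $[0,1]$. Keeping finitely
many of them gives an upper bound. By Proposition \ref{tight} the count
reduces to one in a bounded region, where it is a product of local
volumes. The change of variables formula of op.~cit.\ evaluates the
volume at $v$ as
\[
c_v\int_{D_v}\frac{\#Y_v}{\#E(\bQ_v)[n]}\,da\,db ,
\]
where $\prod_vc_v$ is the Tamagawa number $n$ of $G_n$. Here, for
$p\notin S$, the set $D_p$ is defined by $p^2\nmid\Delta$ and $Y_p$ is
the set of Kummer classes. The bound follows from
$\prod_v\#(E(\bQ_v)/nE(\bQ_v))/\#E(\bQ_v)[n]=1$.

For $n=2$, the local weight at an odd prime $p\notin S$ is $1$ unless
$p^2\mid\Delta$. The uniformity estimate \cite[Theorem 2.13]{BS15} then
shows that the discarded primes contribute negligibly, which gives
equality.
\end{proof}

\section{Localization at auxiliary primes}\label{S3}

Fix a family $\cF$ as in \S\ref{fam} and a finite set of primes
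$\Sigma\supset S$. Let $H^1_\Sigma(E)\subset H^1(\bQ,E[2])$ be the
group of classes unramified at the primes outside $\Sigma$. A prime
$q\notin S$ is a \emph{transposition prime} for $E$ if $q\nmid\Delta$
and Frobenius at $q$ has order $2$ on $E[2]$. For such $q$ the space
$H^1(\bQ_q,E[2])$ has dimension $2$, and its unramified subspace is
$\bF_2$. If also $q\notin\Sigma$, localization is thus a linear form
\[
\loc_q\colon H^1_\Sigma(E)\to\bF_2 .
\]

\begin{prop}\label{weyl}
For every $\eps>0$ there is an $N$ with the following property. Let
$\cQ$ be a set of $N$ primes outside $\Sigma$, and let $H$ be large.
Then for all but a proportion $\eps$ of $E\in\cF(H)$, every linear form
$\lambda$ on $H^1_\Sigma(E)$ satisfies
\begin{equation}\label{equi}
1-\eps\le\frac{2\,\#H^1_\Sigma(E)}{N}\cdot
\#\{\text{transposition primes }q\in\cQ:\loc_q=\lambda\}\le1+\eps .
\end{equation}
\end{prop}

\begin{proof}
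For $\beta\in H^1_\Sigma(E)$ put $s_q(\beta)=(-1)^{\loc_q\beta}$ if $q$
is a transposition prime, and $s_q(\beta)=0$ otherwise. We parametrize
the pairs $(E,\beta)$ with $\beta\ne0$ by self-adjoint operators, as in
\cite{BHS20}.

Let $f=x^3+ax+b$ and $L=\bQ(\theta)$ with $f(\theta)=0$. Then
$H^1(\bQ,E[2])$ is the group of classes of square norm in
$L^\times/L^{\times2}$. Represent $\beta$ by an element of $L^\times$.
It has even valuation outside $\Sigma$, so there is a fractional ideal
$\fa$ such that $\beta\fa^2$ is integral, squarefree, and supported on
$\Sigma$. The index $[\mathcal O_L:\bZ[\theta]]$ divides a fixed
integer $c$ supported on $S$. The form
\[
Q(x,y)=c\Tr_{L/\bQ}\big(\beta xy/f'(\theta)\big)
\]
is therefore integral on $\fa$, and its determinant is nonzero,
bounded, and supported on $\Sigma$. So $(\fa,Q)$ belongs to a finite
list of ternary lattices. Multiplication by $\theta$ is an element $T$
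of the rank $5$ lattice $\Lambda_Q$ of integral self-adjoint operators
of trace $0$. The rational isometry class of $(Q,T)$ determines
$(E,\beta)$.

We claim that, for every $\eta>0$, all but $\eta H^{20}$ of the pairs
are represented by a $T$ of size $O_\eta(H^4)$. The real orbit of
$T/H^4$ meets a fixed compact set. If $Q$ is anisotropic, then
$\SO(Q)(\bZ)$ is cocompact in $\SO(Q)(\bR)$, and the claim follows. If
$Q$ is isotropic, restricting $x\mapsto Q(x,Tx)$ to the conic
$Q(x,x)=0$ identifies $(\SO(Q),\Lambda_Q\otimes\bQ)$ with
$(\PGL_2,V_2(\bQ))$. The lattices are commensurable, and so are the
arithmetic groups. A rational root $x$ of the resulting quartic would
give $\beta x^2\in\bQ^\times$, so that $\beta$, having square norm,
would be a square. Thus the quartic is generic, and the claim follows
from Proposition \ref{tight}. In particular,
\begin{equation}\label{first}
\sum_{E\in\cF(H)}\#H^1_\Sigma(E)\ll H^{20}.
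\end{equation}

For $q\notin\Sigma$ the number $s_q(\beta)$ depends only on
$T\bmod q$. Indeed, suppose that $f\bmod q$ is the product of
$x-\theta_0$ and an irreducible quadratic, and let $e$ be an
eigenvector for $\theta_0$. Then $s_q(\beta)$ is the Legendre symbol of
$cf'(\theta_0)Q(e,e)$. The self-adjoint operators over $\bF_q$ with
this characteristic polynomial form two orbits under the orthogonal
group. They correspond to the two classes in
$(\bF_q\times\bF_{q^2})^\times$ modulo squares with a prescribed norm.
The two orbits have the same size and opposite symbols. So $s_q$ has
mean $0$ on $\Lambda_Q/q\Lambda_Q$.

Fix $\delta>0$. By the Chinese remainder theorem and Chebyshev's
inequality, a proportion at most $1/(\delta^2N)+o(1)$ of the $T$ in a
large box satisfy $|\sum_{q\in\cQ}s_q|>\delta N$. Choose $\eta$ small
and then $N$ large. We find that, outside an arbitrarily small
proportion of $\cF(H)$,
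\[
\Big|\sum_{q\in\cQ}s_q(\beta)\Big|\le\delta N\quad
\text{for all }\beta\neq0,\qquad
\Big|\sum_{q\in\cQ}s_q(0)-\frac N2\Big|\le\delta N .
\]
The second inequality is Chebyshev's inequality for $(a,b)$, since $q$
is a transposition prime with probability $\frac12(1-\frac1q)$.

By \eqref{first}, there is an $R$ independent of $\cQ$ such that
$\#H^1_\Sigma(E)\le R$ outside a proportion $\eps/2$ of the family. The
middle term of \eqref{equi} equals
\[
\frac2N\sum_\beta(-1)^{\lambda(\beta)}\sum_{q\in\cQ}s_q(\beta),
\]
so it suffices to take $\delta=\eps/(2R)$.
\end{proof}

\subsection{Layers}\label{layers}
A sequence of \emph{layers} consists of nonempty finite sets of primes
$\cQ_1,\dots,\cQ_k$ such that, with
$\Sigma_j=S\cup\cQ_1\cup\dots\cup\cQ_j$, every prime of $\cQ_j$ is
congruent to $1$ modulo $8\prod_{p\in\Sigma_{j-1}}p$. For $0<\eps<1$ we
call $E$ \emph{regular} if \eqref{equi} holds for
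$(\Sigma,\cQ)=(\Sigma_{j-1},\cQ_j)$, for every $j$ and every $\lambda$.
In particular, every linear form on $H^1_{\Sigma_{j-1}}(E)$ is then
$\loc_q$ for some $q\in\cQ_j$.

Given $k$ and $\eps$, repeated use of Proposition \ref{weyl} gives
layers for which all but a proportion $\eps$ of $\cF(H)$ is regular.

\section{The second descent under a quadratic twist}\label{S4}

\subsection{The setup}\label{setup}
Fix layers, a curve $E\in\cF(H)$, and a nonzero $\alpha\in\Sel_2(E)$.
For $v\in S$ fix a Kummer lift $x_v\in H^1(\bQ_v,E[4])$ of $\alpha_v$.
Write $M=E[2]$, and identify it with $E^d[2]$ for every $d$.

A positive integer $d$ is \emph{admissible} if it is a product of
transposition primes $q$ with $\alpha_q=0$, taken from distinct layers.
Each of these primes is a square at $\infty$ and at the primes of $S$.
By quadratic reciprocity, it is also a square at every other prime
factor of $d$.

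Let $\Lambda_v(d)\subset H^1(\bQ_v,M)$ be the group of Kummer classes
of $E^d$. For $v\nmid d$ it equals $\Lambda_v=\Lambda_v(1)$, which is
the unramified subspace if $v$ is a prime outside $S$. For $q\mid d$ it
is a line different from the unramified one. See
\cite[Lemmas 2.9--2.11]{MR10}. Put $\Sel(d)=\Sel_2(E^d)$. Define
$\Sel^-(d)$ and $\Sel^+(d)$ by replacing $\Lambda_v$, for $v\in S$, by
$\bF_2\alpha_v$ and by $\alpha_v^\perp$, respectively. Then
\[
\alpha\in\Sel^-(d)\subset\Sel(d)\subset\Sel^+(d).
\]
The local conditions of the outer two groups are dual to each other, so
Poitou--Tate duality gives
\begin{equation}\label{kappa}
\#\Sel^+(d)=\kappa\cdot\#\Sel^-(d),\qquad
\kappa=\prod_{v\in S}[\alpha_v^\perp:\Lambda_v].
\end{equation}
If $d$ involves only the first $j$ layers, then
$\Sel^+(d)\subset H^1_{\Sigma_j}(E)$.

\begin{lemma}\label{step}
Let $dq$ be admissible, with $q$ prime.
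\begin{enumerate}[label={\upshape(\alph*)}]
\item If $\loc_q$ is nonzero on $\Sel(d)$, then $\Sel(dq)$ is its
kernel. Otherwise $\Sel(dq)$ contains $\Sel(d)$ with index $2$.
\item If $\loc_q$ is nonzero on $\Sel^+(d)$, then $\Sel^-(dq)$ is the
kernel of $\loc_q$ on $\Sel^-(d)$. Otherwise $\Sel^-(dq)$ contains
$\Sel^-(d)$ with index $2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case of either part, the dual Selmer group contains a
class that spans the unramified line at $q$. By reciprocity, every
class of the new group is unramified at $q$. It also lies in
$\Lambda_q(dq)$, so it is trivial at $q$.

The second case of (a) is \cite[Corollary 3.4]{MR10}, applied to $E^d$
and $\bQ(\sqrt q)$. It shows that $\Sel(dq)$ is then obtained from
$\Sel(d)$ by dropping the condition at $q$. In the second case of (b),
dropping the condition at $q$ doubles the size of $\Sel^-(d)$, by
duality. The larger group lies in $\Sel(dq)$ by the previous remark, so
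it is $\Sel^-(dq)$.
\end{proof}

\subsection{The obstruction to lifting}\label{phi}
Fix a cocycle $\tilde\alpha$ representing $\alpha$. Identify $E^d[4]$
with $E[4]$, with the Galois action twisted by the character $\chi_d$
of $\bQ(\sqrt d)$. A \emph{$d$-lift}, global or local, is a cocycle
$\xi$ with values in $E^d[4]$ such that $2\xi=\tilde\alpha$. Every
class lifting $\alpha$ is represented by a $d$-lift.

A global $d$-lift $\xi$ exists. Indeed, the obstruction is a locally
trivial class in $H^2(\bQ,M)$. The group of such classes is dual to the
group of locally trivial classes in $H^1(\bQ,M)$, which vanishes
because the Sylow $2$-subgroup of $S_3$ is cyclic.

For $v\in S$ the character $\chi_d$ is trivial at $v$, and we fix once
and for all a local lift $\xi_v$ representing $x_v$. At every other
place choose a local $d$-lift $\xi_v$ with Kummer class. Then
$\eta_v=\xi-\xi_v$ is a local cocycle with values in $M$. We set
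\[
\varphi_d(\beta)=\sum_v\langle\eta_v,\beta_v\rangle
\qquad\text{for }\beta\in\Sel^+(d).
\]
Almost all terms vanish. The sum is independent of $\xi$, by
reciprocity. It is independent of $\xi_v$ for $v\notin S$, because two
choices differ by a class in $\Lambda_v(d)$. On $\Sel(d)$ the form
$\varphi_d$ is the Cassels--Tate pairing with $\alpha$
\cite[proof of Proposition I.6.9]{Mil06}. This pairing is alternating
\cite{Cas62}, so
\begin{equation}\label{alt}
\varphi_d(\alpha)=0 .
\end{equation}

\begin{lemma}\label{lift}
Let $d$ be admissible.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $\varphi_d$ vanishes on $\Sel^+(d)$, then $\alpha$ has a lift
in $\Sel_4(E^d)$ whose component at each $v\in S$ is $\pm x_v$.
\item If $\varphi_d$ vanishes on $\Sel^-(d)$, then $\alpha$ has at
least $\kappa\cdot\#\Sel^-(d)$ lifts in $H^1(\bQ,E^d[4])$ that are
Kummer outside $S$ and lie in $x_v+i(\alpha_v^\perp)$ for each
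$v\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\varphi_d$ vanishes on $\Sel^\pm(d)$. By Poitou--Tate
duality there is a $z\in H^1(\bQ,M)$ such that every $\eta_v-z_v$
satisfies the local condition of $\Sel^\mp(d)$. Consider the lift
$\xi-i(z)$. Part (a) follows because $x_v+i(\alpha_v)=3x_v=-x_v$. In
(b) we may also add any element of $i(\Sel^+(d))$. The map $i$ is
injective on $H^1(\bQ,M)$ because $E(\bQ)[2]=0$, so \eqref{kappa}
gives the count.
\end{proof}

\begin{lemma}\label{add}
Let $dee'$ be admissible, and let $\beta\in\Sel^+(d)$ be trivial at the
primes dividing $ee'$. Then
\[
\varphi_d(\beta)+\varphi_{de}(\beta)+\varphi_{de'}(\beta)
+\varphi_{dee'}(\beta)=0 .
\]
\end{lemma}

\begin{proof}
The class $\beta$ lies in all four groups $\Sel^+$. Write the
characters additively, with values in $\bF_2$. A function $\xi$ with
$2\xi=\tilde\alpha$ is a $d$-lift exactly when
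\[
\xi(\sigma\tau)=\xi(\sigma)+\sigma\xi(\tau)
+\chi_d(\sigma)\,\sigma\tilde\alpha(\tau),
\]
where the action is the untwisted one. Hence, if $\xi_0,\xi_1,\xi_2$
are global lifts for $d,de,de'$, then $\xi_1+\xi_2-\xi_0$ is one for
$dee'$. These four lifts have sum
$2\xi_1+2\xi_2=2\tilde\alpha=0$.

At every place, the restrictions of $\chi_e$ and $\chi_{e'}$ generate a
group of order at most $2$. Indeed, one of them is trivial at $\infty$
and at each prime dividing $ee'$, and elsewhere both are unramified.
The four local twists therefore coincide in pairs. We may choose the
local lifts to be equal within each pair, and then their sum is also
$2\tilde\alpha=0$. So the four cocycles $\eta_v$ have sum $0$ at every
place.
\end{proof}

We cannot evaluate $\varphi_{dq}-\varphi_d$ for a given $q$. The next
lemma makes this unnecessary.

\begin{lemma}\label{color}
For every $c\ge1$ there is an $n_0(c)\ge2$ with the following property.
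If $n\ge n_0(c)$ is even and the nonzero vectors of $\bF_2^n$ are
colored with at most $c$ colors, then some basis contains an even
number of vectors of each color.
\end{lemma}

\begin{proof}
Call a color \emph{popular} if at least $2^n/(4c)$ vectors have it, and
put $h=\lceil\log_2(4c)\rceil$. Fewer than $2^n/4$ vectors have an
unpopular color, so those of popular colors span $\bF_2^n$. The vectors
of a single popular color span a subspace of codimension at most $h$.
For $n\ge h+c(h+1)$ we can therefore choose, one vector at a time, a
basis of vectors of popular colors with at least $h+1$ vectors of each
popular color.

Since $n$ is even, an even number of colors occur an odd number of
times in this basis. Take two of them, say red and blue. The basis
vectors that are not red span a subspace of codimension greater than
$h$. Some blue vector lies outside this subspace, and we can exchange
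it for a red basis vector. Red and blue now both occur an even number
of times, and the other colors are unaffected. Repeat with the
remaining colors.
\end{proof}

For the rest of this section, assume that $E$ is regular and that there
are enough layers for the stated choices.

\begin{lemma}\label{down}
Let $d$ be admissible and involve only the first $j$ layers. Let
$B\subset\Sel^+(d)$ be a subspace containing $\alpha$, and put
$A=B\cap\Sel(d)$. Suppose that $n=\dim\Sel(d)/A$ is even and at least
$n_0(\#B)$. Then there is an admissible $e$, involving only the next
$2^n$ layers, such that
\[
\Sel(de)=A,\qquad B\subset\Sel^+(de),\qquad
\varphi_{de}|_B=\varphi_d|_B .
\]
\end{lemma}

\begin{proof}
Every nonzero linear form $\lambda$ on $\Sel(d)/A$ extends to a form on
$\Sel^+(d)$ that vanishes on $B$. By regularity we can choose a prime
$q_\lambda$ for which $\loc_{q_\lambda}$ is this extension, using a
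different layer for each $\lambda$. Color $\lambda$ by the linear form
$(\varphi_{dq_\lambda}-\varphi_d)|_B$. Let $e$ be the product of the
$q_\lambda$ over a basis provided by Lemma \ref{color}.

Repeated use of Lemma \ref{step}(a) gives $\Sel(de)=A$. The classes of
$B$ are trivial at the primes dividing $e$, so they lie in
$\Sel^+(de)$. By Lemma \ref{add}, the form
$(\varphi_{de}-\varphi_d)|_B$ is the sum of the colors of the basis,
which is $0$.
\end{proof}

\begin{prop}\label{finish}
For every $n$ there is an $l=l(n,\kappa)$ with the following property.
Let $d$ be admissible and involve only the first $j$ layers. Suppose
that $\dim\Sel(d)$ is odd and at most $n$, and that $\varphi_d$ is
nonzero on $\Sel^-(d)$. Then there is an admissible $d'$, involving
only the first $j+l$ layers, with $\Sel(d')=\bF_2\alpha$ and
$\varphi_{d'}=0$.
\end{prop}

\begin{proof}
Choose $\gamma\in\Sel^-(d)$ with $\varphi_d(\gamma)=1$. Fix an odd
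integer $w>n_0(2\kappa)$ and an integer $h$ with
$2h\ge w+n_0(2^w)+\log_2\kappa$. We twist three times.

First, take one prime $q$ from each of the next $4h$ layers, such that
$\loc_q$ vanishes on all of $H^1_{\Sigma_{\nu-1}}(E)$ when
$q\in\cQ_\nu$. Some $2h$ of these primes give the same value of
$\varphi_{dq}(\gamma)$. Let $d_1$ be their product with $d$. By Lemmas
\ref{step} and \ref{add},
\[
\dim\Sel(d_1)=\dim\Sel(d)+2h,\qquad\gamma\in\Sel^-(d_1),\qquad
\varphi_{d_1}(\gamma)=1 .
\]

Second, \eqref{kappa} gives $\dim\Sel^-(d_1)\ge w$. Choose a subspace
$A\subset\Sel^-(d_1)$ of dimension $w$ containing $\alpha$ and
$\gamma$. Its codimension in $\Sel(d_1)$ is even and at least
$n_0(2^w)$. Lemma \ref{down} with $B=A$ gives $d_2$ with $\Sel(d_2)=A$
and $\varphi_{d_2}(\gamma)=1$. Moreover $\Sel^-(d_2)=A$, because the
conditions at $S$ have not changed.

Third, since $\varphi_{d_2}$ is nonzero on $A$, the subspace $A$ has a
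complement $B_0$ in $\Sel^+(d_2)$ on which $\varphi_{d_2}$ vanishes. By
\eqref{kappa}, the space $B=\bF_2\alpha\oplus B_0$ has order $2\kappa$.
By \eqref{alt}, $\varphi_{d_2}$ vanishes on $B$. As $w-1$ is even and
at least $n_0(2\kappa)$, Lemma \ref{down} gives $d'$ with
$\Sel(d')=\bF_2\alpha$ and $\varphi_{d'}|_B=0$. Finally, \eqref{kappa}
shows that $\#\Sel^+(d')=2\kappa$, so $\Sel^+(d')=B$.

We have used at most $l=4h+2^{n+2h}+2^w$ layers.
\end{proof}

\section{Generators with prescribed local components}\label{S5}

\subsection{The pairs}
Fix a family $\cF$ whose sets $D_v$ are small enough for the
identifications of \S\ref{orbits}. For $v\in S\cup\{\infty\}$ fix a
constant class $x_v\in E(\bQ_v)/4E(\bQ_v)$. Let $\cP(H)$ be the set of
pairs $(E,\alpha)$ with $E\in\cF(H)$ and $0\neq\alpha\in\Sel_2(E)$ such
that $x_v$ lifts $\alpha_v$ for all these $v$. By Proposition
\ref{mass}, $\#\cP(H)\asymp H^{20}$. The number $\kappa$ of
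\eqref{kappa} is the same for all pairs. We now show that the
hypothesis of Proposition \ref{finish} often holds.

\begin{prop}\label{start}
There are integers $n$ and $J$ with the following property. For every
$k>J$ one can choose $\eps$ and layers $\cQ_1,\dots,\cQ_k$ such that,
for $\gg H^{20}$ regular curves $E\in\cF(H)$, there are a pair
$(E,\alpha)\in\cP(H)$ and an admissible $d$ involving only the first
$J+1$ layers, with $\dim\Sel(d)$ odd and at most $n$, and with
$\varphi_d$ nonzero on $\Sel^-(d)$.
\end{prop}

\begin{proof}
Put $\delta=1/(128\kappa^2)$. By \eqref{second} we can fix $R$ such
that the pairs with $\#\Sel_2(E)>R$ form a proportion at most
$\delta/10$ of $\cP(H)$. Fix $J\ge2$ with
$2^{-J}(R+6)\le\delta/4$, and put $n=\lceil\log_2R\rceil+J+1$. Given
$k$, choose layers as in \S\ref{layers} for a small $\eps$. The implied
constants in the error terms below may depend on $\cF$, $R$, and $J$,
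but not on $\eps$ or on the layers. By \eqref{second} and the
Cauchy--Schwarz inequality, the pairs with $E$ not regular form a
proportion $O(\sqrt\eps)$ of $\cP(H)$.

For admissible $d$, put $f(d)=\#\Sel^-(d)$ if $\varphi_d$ vanishes on
$\Sel^-(d)$, and $f(d)=0$ otherwise. For a regular pair, choose
$q_1,q_2,\dots$ independently, with $q_j$ uniform among the
transposition primes $q\in\cQ_j$ with $\alpha_q=0$. Put
$d_j=q_1\cdots q_j$ and $s_j=\#\Sel^-(d_j)$. We estimate the
expectation $\bE f(d_j)$ for $j\in\{J,J+1\}$ in two ways.

\smallskip
\emph{The upper bound.} Fix a product $d$ of one prime from each of the
first $j$ layers. As $E$ runs through the curves of $\cF(H)$ for which
these are transposition primes, the twists $E^d=E_{d^2a,d^3b}$ form a
family in the sense of \S\ref{fam}, with set of primes
$S\cup\{q:q\mid d\}$. We apply Proposition \ref{mass} to it twice.

In degree $2$, take $Y_v=\{\alpha_v\}$ for $v\in S\cup\{\infty\}$ and
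$Y_q=\{0\}$ for $q\mid d$. This counts exactly the pairs in $\cP(H)$
for which $d$ is admissible. In degree $4$, take
$Y_v=x_v+i(\alpha_v^\perp)$ for $v\in S$, which is allowed by
\eqref{obs}. At $\infty$ and at $q\mid d$, take all Kummer lifts of
$\alpha_v$.

The Kummer lifts of $\alpha_v$ form a coset of $i(\Lambda_v(d))$, and
they make up a proportion $1/\#\Lambda_v(d)$ of all Kummer classes.
Moreover, $\ker i\subset\Lambda_v(d)$. So the ratio of the two values
of $y_v$ is $[\alpha_v^\perp:\Lambda_v]$ for $v\in S$ and is $1$ at the
other places. The second count is therefore at most $2\kappa+o(1)$
times the first. By Lemma \ref{lift}(b), the average of $f(d)$ over the
pairs for which $d$ is admissible is at most $2+o(1)$.

Now sum over $d$. A regular pair has
$(1+O(\eps))\prod_{\nu\le j}(\#\cQ_\nu/4)$ admissible $d$ of this form,
and any pair has at most $\prod_{\nu\le j}\#\cQ_\nu$. Hence
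\begin{equation}\label{upper}
\text{the average of }\ \bE f(d_J)+\bE f(d_{J+1})\
\text{ over regular pairs is at most }\ 4+O(\sqrt\eps)+o(1).
\end{equation}

\smallskip
\emph{The lower bound.} Take a regular pair with $\#\Sel_2(E)\le R$,
and condition on $d_{j-1}$. Up to a relative error $O(\eps)$, the form
$\loc_{q_j}$ is uniform among the forms on $\Sel^+(d_{j-1})$ that kill
$\alpha$. Write $s=s_{j-1}$. By Lemma \ref{step}(b) and \eqref{kappa},
up to errors $O(\eps)$,
\[
\Prob(s_j=s/2)=1-\frac2s,\qquad\Prob(s_j=2s)=\frac2{\kappa s},
\]
and otherwise $s_j=s$. It follows that
$\bE s_j=\frac12\bE s_{j-1}+1+2/\kappa+O(\eps)$. So, for
$j\in\{J,J+1\}$,
\begin{equation}\label{walk}
|\bE s_j-(2+4/\kappa)|\le\delta/4+O(\eps),\qquad
\Prob(s_j\ge8)\ge\delta-O(\eps).
\end{equation}
For the second inequality, note that $s_j\ge8$ is certain if
$s_{j-2}\ge32$. Otherwise it follows from two successive doublings,
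which have probability at least
$\frac2{16\kappa}\cdot\frac2{32\kappa}-O(\eps)$.

Call such a pair \emph{bad} if $\varphi_{d_j}$ vanishes on
$\Sel^-(d_j)$ whenever $j\in\{J,J+1\}$ and $\dim\Sel(d_j)$ is odd. By
Lemma \ref{step}(a), the parity of $\dim\Sel(d_j)$ alternates with $j$.
Write $\{J,J+1\}=\{j,j'\}$, where $j$ gives odd dimension. For a bad
pair we have $f(d_j)=s_j$. Also $f(d_{j'})=2$ whenever $s_{j'}=2$, by
\eqref{alt}. Since $s_{j'}\ge2$ is a power of $2$, this gives
\[
f(d_{j'})\ge4-s_{j'}+4\cdot\mathbf 1_{s_{j'}\ge8}.
\]
By \eqref{walk}, for small $\eps$ every bad pair satisfies
\[
\bE f(d_J)+\bE f(d_{J+1})\ge4+3\delta .
\]

\smallskip
For small $\eps$ and large $H$, the bound in \eqref{upper} is at most
$4+\delta$. The bad pairs then form a proportion at most
$(4+\delta)/(4+3\delta)\le1-\delta/3$ of the regular pairs. By the
choice of $R$, there remain $\gg H^{20}$ regular pairs with
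$\#\Sel_2(E)\le R$ that are not bad. They have the required property,
and each curve occurs in at most $R$ of them.
\end{proof}

\begin{thm}\label{twists}
There is a finite set $\mathcal D$ of positive integers, all squares in
$\bQ_p$ for $p\in S$, with the following property. For $\gg H^{20}$
curves $E\in\cF(H)$ there is a $d\in\mathcal D$ such that $E^d(\bQ)$
has rank $1$, $\Sha(E^d/\bQ)[2]=0$, and a generator of
$E^d(\bQ)/4E^d(\bQ)$ maps to $\pm x_v$ for every
$v\in S\cup\{\infty\}$.
\end{thm}

\begin{proof}
Apply Proposition \ref{start} with $k=J+1+l(n,\kappa)$, and then
Proposition \ref{finish}. For $\gg H^{20}$ curves we obtain $\alpha$
and an admissible $d$ with $\Sel(d)=\bF_2\alpha$ and $\varphi_d=0$. The
layers do not depend on $H$, so $d$ lies in a fixed finite set. By
Theorem \ref{conv}, the curve $E^d$ has rank $1$ and
$\Sha(E^d/\bQ)[2]=0$. Hence
$\Sel_4(E^d)=E^d(\bQ)/4E^d(\bQ)\cong\bZ/4\bZ$.

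The lift of $\alpha$ given by Lemma \ref{lift}(a) generates this group
and has the required components at $S$. Its component at $\infty$ is
determined by $\alpha_\infty$, because $2E(\bR)=4E(\bR)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Enlarge the set of places so that it contains $2$, $3$, and $\infty$.
Rescale the local equations to be integral, and apply Theorem
\ref{twists}. We obtain $\gg H^{20}$ curves $E^d$ of height
$O(H^{24})$, and each isomorphism class occurs a bounded number of
times. The total number of curves of that height is $O(H^{20})$.
\end{proof}

\section{Soluble intersections of two quadrics}\label{S6}

\begin{proof}[Proof of Theorem \ref{models}]
We may assume that $2,3\in S$ and that each $U_p$ is compact. Put
$U=U_\infty\times\prod_{p\in S}U_p$ and
$\bQ_S=\bR\times\prod_{p\in S}\bQ_p$. For each
$v\in S\cup\{\infty\}$, choose a smooth soluble model $u_v$ in the open
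set $\cG(\bQ_v)U_v$, scaled to have integral invariants if $v$ is
finite. Let $x_v$ be its class. As $\pi$ is smooth at $u_v$, it has a
continuous section through $u_v$ over a small neighborhood $D_v$ of
$\pi(u_v)$. We may assume that this section has constant class $x_v$
and takes values in $\cG(\bQ_v)U_v$.

Apply Theorem \ref{twists} to these data. Each of the $\gg H^{20}$
curves $E_{a,b}$ gives a generic rational orbit of models $u$ with
$\pi(u)=(d^2a,d^3b)$, with local classes $\pm x_v$, and with $C_u(\bQ)$
infinite. This orbit meets $V(\bZ)$ by \cite[Theorem 1.1]{CFS10}; see
\cite[\S2]{BS13}. By Proposition \ref{tight}, after discarding at most
half of the curves we may take $u\in V(\bZ)\cap H\Omega$ for a fixed
compact set $\Omega$.

Let $K\subset\Omega\times\prod_{p\in S}V(\bZ_p)$ be the set of tuples
for which there is a $d\in\mathcal D$ such that, at each $v$, the
invariants lie in $\{(d^2a,d^3b):(a,b)\in D_v\}$ and the class is
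$\pm x_v$. This set is compact and contains $(u/H,u)$. Since $d$ is a
square in each $\bQ_v$, \S\ref{orbits} shows that
$K\subset\cG(\bQ_S)U$. The group $\cG(\bQ)$ is dense in $\cG(\bQ_S)$,
so
\[
K\subset g_1^{-1}U\cup\dots\cup g_s^{-1}U
\qquad\text{for some }g_1,\dots,g_s\in\cG(\bQ).
\]
Choose a positive integer $N$ such that each $Ng_\nu$ preserves
$V(\bZ_p)$ for all $p\notin S$, and so close to $1$ at each $p\in S$
that $NU_p=U_p$. For each of our $u$, some $Ng_\nu u$ is integral, lies
in $NH\cdot U_\infty$ and in every $U_p$, and defines a curve
isomorphic to $C_u$. Its invariants determine $(a,b)$ up to a bounded
number of possibilities. Replacing $H$ by $H/N$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{K3}]
Having a smooth soluble fiber at $t$ is an open condition on
$t\in\bP^m(\bQ_v)$. By weak approximation we may take the same
$t\in\bP^m(\bQ)$ at all the given places. After a change of variables
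in $\GL_{m+1}(\bZ)$, we may assume that $t=(1,0,\dots,0)$. Then
$W=V\oplus W'$, where the first projection is $F\mapsto F(t)$. Each
$\mathcal U_v$ contains a product $U_v\times U'_v$ of nonempty open
sets with $U_v$ as in Theorem \ref{models}. Apply that theorem and let
the component in $W'$ vary freely.
\end{proof}

\section{The Hasse principle for random fibrations}\label{S7}

Let $m\ge22$. Let $\cS\subset V(\bZ)$ be the set of $u$ for which $C_u$
is a smooth curve with infinitely many rational points. Let
$\cB\subset W(\bZ)$ be the set of $F$ such that $X_F$ is everywhere
locally soluble but $F(t)\notin\cS$ for all $t\in\bZ^{m+1}$. We assume
that $\cB$ has positive upper density and derive a contradiction.

\subsection{Limit densities}\label{limits}
For a lattice $\Lambda$ of rank $N$, put
$\overline\Lambda=(\Lambda\otimes\bR)\times(\Lambda\otimes\widehat\bZ)$.
The measures $H^{-N}\sum_{x\in\Lambda}\delta_{(x/H,x)}$ converge
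vaguely to a Haar measure on $\overline\Lambda$. If the sum is
restricted to a subset of $\Lambda$, then every vague limit has a
density with values in $[0,1]$.

Write $\overline V$ and $\overline W$ for the spaces attached to
$V(\bZ)$ and $W(\bZ)$. From now on let $N=\dim W$, and put
$\cW=[-1,1]^N\times W(\widehat\bZ)$. Choose a sequence of values of $H$
along which $\cS$ has a limit density $\sigma$ on $\overline V$, and
$\cB$ has a limit density whose restriction $\rho$ to $\cW$ is nonzero.
We extend $\rho$ by $0$. Solubility over $\bQ_v$ is a closed condition
on $F$, so $\rho$ is supported on those $F\in\cW$ for which
$X_F(\bQ_v)\ne\emptyset$ for all $v$.

For $\mu>0$, the function
$\sigma_\mu(u)=\sigma(\mu^ru_\infty,u_{\mathrm{fin}})$ is the limit
density of $\cS$ at the scales $\mu^rH$. Let $\sigma_*$ be a weak-$*$
limit in $L^\infty(\overline V)$ of $\sigma_{\mu_j}$, for some sequence
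$\mu_j\to\infty$. Suppose that $U=\prod_vU_v$ is bounded, that the
$U_v$ are as in Theorem \ref{models}, and that $U_p=V(\bZ_p)$ for
$p\notin S$. That theorem, applied to a smaller open set with compact
closure in $U$, bounds $\int_U\sigma_\mu$ from below independently of
$\mu$. Hence
\begin{equation}\label{positive}
\int_U\sigma_*>0 .
\end{equation}

Let $T_\infty=\bR^{m+1}\setminus\{0\}$, let
$T_p=\bZ_p^{m+1}\setminus p\bZ_p^{m+1}$, and put $T=\prod_vT_v$. For
$t\in T$, evaluation $F\mapsto F(t)$ is a surjective homomorphism
$\overline W\to\overline V$.

\begin{lemma}\label{indep}
For every $t\in T$ we have $\int\rho(F)\sigma_*(F(t))\,dF=0$.
\end{lemma}

\begin{proof}
For primitive $t\in\bZ^{m+1}$ put $I(t)=\int\rho(F)\sigma(F(t))\,dF$.
We first show that
\begin{equation}\label{bessel}
I(t^1)+\dots+I(t^n)\le2^N\sqrt n
\end{equation}
for pairwise nonproportional primitive vectors $t^1,\dots,t^n$.

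Let $\sigma'\colon\overline V\to[0,1]$ be continuous with compact
support, and within $\eta$ of $\sigma$ in the $L^1$ norm on a compact
set containing all the images $F(t^\nu)$ with $F\in\cW$. For
$F\in W(\bZ)$ put
\[
g_\nu(F)=\mathbf 1_\cS(F(t^\nu))-\sigma'\big(F(t^\nu)/H,F(t^\nu)\big),
\]
and use the inner product $(g,g')=H^{-N}\sum_{|F|\le H}g(F)g'(F)$. By
the definition of $\cB$, along our sequence of $H$,
\[
(\mathbf 1_\cB,g_\nu)\longrightarrow
-\int\rho(F)\sigma'(F(t^\nu))\,dF=-I(t^\nu)+O(\eta).
\]

For $\nu\ne\nu'$, the map $F\mapsto(F(t^\nu),F(t^{\nu'}))$ sends
$W(\bZ)$ onto a subgroup of finite index in $V(\bZ)^2$. An element
$(u,u')$ of this subgroup has $H^{N-40}(\omega(u/H,u'/H)+o(1))$
preimages with $|F|\le H$, uniformly in $(u,u')$. Here $\omega$ is the
volume of a slice of the cube, so it is bounded, compactly supported,
and continuous outside a null set. Consequently
\[
(g_\nu,g_{\nu'})\longrightarrow
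\int_\cW(\sigma-\sigma')(F(t^\nu))\cdot
(\sigma-\sigma')(F(t^{\nu'}))\,dF=O(\eta).
\]
Also $(g_\nu,g_\nu)$ and $(\mathbf 1_\cB,\mathbf 1_\cB)$ are at most
$2^N+o(1)$. Apply the Cauchy--Schwarz inequality to
$(\mathbf 1_\cB,\sum_\nu g_\nu)$ and let $\eta\to0$. This proves
\eqref{bessel}. It follows that $I(t)\to0$ as $|t|\to\infty$.

Now let $t\in T$. Primitive integer vectors have positive density in
every dilated real ball and every primitive congruence class. We can
therefore choose primitive $t^j\in\bZ^{m+1}$ with
$(t^j/\mu_j,t^j)\to t$ in $T$. Write $(t^j/\mu_j,t^j)=h_jt$ with
$h_j\to1$ in $\GL_{m+1}(\bR\times\widehat\bZ)$. Then
\[
I(t^j)=\int\rho(F)\,\sigma_{\mu_j}\big((F\circ h_j)(t)\big)\,dF .
\]
The translates of $\rho$ by $h_j$ converge to $\rho$ in $L^1$, and the
image of $\rho\,dF$ under evaluation at $t$ has an $L^1$ density. So
the right side tends to $\int\rho(F)\sigma_*(F(t))\,dF$, whereas the
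left side tends to $0$.
\end{proof}

\begin{lemma}\label{local}
Regard $F$ as a map $\bA^{m+1}\to V$. Almost every $F\in\cW$ has the
following properties.
\begin{enumerate}[label={\upshape(\alph*)}]
\item For every $v$ with $X_F(\bQ_v)\neq\emptyset$, there is a
$t\in T_v$ at which $F$ is a submersion and $C_{F(t)}$ is a smooth
curve with a $\bQ_v$-point.
\item For all but finitely many $p$, every element of $V(\bZ_p)$ is the
image of a $t\in T_p$ at which $F$ is a submersion.
\end{enumerate}
\end{lemma}

\begin{proof}
For $F$ outside a proper Zariski closed subset of $W$, the variety
$X_F$ is smooth and geometrically irreducible, its general fiber is a
smooth curve, and $F$ is dominant. If $X_F(\bQ_v)$ is nonempty, it is
then Zariski dense. This proves (a).

For (b) we work over $\bF_p$. The pairs $(F,t)\in W\times\bP^m$ with
$F(t)=0$ and $dF_t$ not surjective form a subset of codimension
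$20+(m-19)=m+1$. The $F$ with infinitely many such geometric points $t$
therefore form a closed subset of codimension at least $2$. This subset
is defined over $\bZ$, so it contains a proportion $O(p^{-2})$ of
$W(\bF_p)$. By the Borel--Cantelli lemma, almost every $F\in\cW$ avoids
it for all large $p$.

For such $F$ and $p$, the scheme $Z=\{F=0\}\subset\bP^m_{\bF_p}$ is a
complete intersection of dimension $m-20\ge2$ with finitely many
singular points. It is geometrically normal and connected, hence
geometrically irreducible. For $u\in V(\bF_p)$, let
\[
Z_u=\{F(t)=s^ru\}\subset\bP^{m+1}.
\]
Its hyperplane section $s=0$ is $Z$. By dimension, every geometric
component of $Z_u$ contains $Z$. As $Z_u$ is smooth at the smooth
points of $Z$, it is geometrically irreducible. The open subset of
$Z_u$ on which $s\neq0$, $t\neq0$, and $dF_t$ is surjective is
nonempty. By the Lang--Weil estimate it has an $\bF_p$-point once $p$
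is large in terms of $m$ and $r$. Hensel's lemma now gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each $V(\bQ_v)$ has a countable basis of open sets. By Lemma
\ref{local}, we can therefore find a set $\cA\subset\{\rho>0\}$ of
positive measure, a finite set of primes $S$, and a set $U=\prod_vU_v$
as in \eqref{positive}, with the following property. For $F\in\cA$ and
every place $v$, each point of $U_v$ is the image of a point of $T_v$
at which $F$ is a submersion. In particular, for a finite set $P$ of
places, a measurable subset of $\prod_{v\in P}U_v$ is null if its
preimage in $\prod_{v\in P}T_v$ is null.

By Lemma \ref{indep}, $\sigma_*(F(t))=0$ for almost all
$(F,t)\in\cA\times T$. For a finite set $P\supset S\cup\{\infty\}$,
define a function on the probability space
$\prod_{p\notin S}V(\bZ_p)$ by
\[
\tau_P(u)=\int_{\prod_{v\in P}U_v}
\sigma_*\big((u'_v)_{v\in P},(u_p)_{p\notin P}\big)\,du' .
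\]
By Fubini's theorem and the preceding paragraph, there is a $t\in T$
such that $\tau_P(F(t))=0$ for almost all $F\in\cA$. Evaluation at $t$
carries the normalized measure on $\cW$ to the Haar probability measure
on $\prod_{p\notin S}V(\bZ_p)$. Hence $\tau_P$ vanishes on a set of
measure at least $\vol(\cA)/\vol(\cW)$, which is positive and
independent of $P$.

On the other hand, as $P$ increases to the set of all places, $\tau_P$
converges in $L^1$ to the constant $\int_U\sigma_*$. This is clear when
$\sigma_*$ is replaced by a function of finitely many coordinates, and
such functions are dense in $L^1(U)$. The constant is positive by
\eqref{positive}, which is a contradiction. So $\cB$ has density $0$.
\end{proof}

\end{document}
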